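\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\pH}{{}^{\mathrm{p}}\mathcal{H}}
\newcommand{\rmH}{\mathrm{H}}
\newcommand{\git}{/\!\!/}
\newcommand{\Fg}{\mathfrak{g}}
\newcommand{\Fh}{\mathfrak{h}}
\DeclareMathOperator{\Sym}{Sym}
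\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\lcdef}{lcdef}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\im}{im}

\title{Local cohomology of reductive quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the composition factors of all local cohomology modules supported on the quotient of a smooth complex variety by a reductive group. This includes the ring of invariants of an arbitrary representation. The factors are intersection cohomology modules of Luna strata, and their coefficients are the cohomology of an explicit complex of ideals generated by Hall induction. For self-dual representations, we solve this complex in closed form in terms of an equivariant Tutte polynomial.

As applications, we compute the local cohomological dimension for the invariants of any number of matrices of any size, for character varieties of free groups, for moduli spaces of semistable bundles on a curve, and for the invariants of binary forms. The formula of Raicu and Weyman for generic determinantal ideals is a special case.
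\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A ring of invariants usually has many more relations than its codimension. Local cohomology bounds from below the number that are needed even set-theoretically: if a closed subvariety $X$ of a smooth variety $B$ is the zero set of $c$ functions, then $\CH^a_X(\CO_B)=0$ for $a>c$. The sheaves $\CH^a_X(\CO_B)$ are $\mathcal{D}$-modules of finite length, and a basic problem is to find their simple factors. A weaker problem, which goes back to Grothendieck and was given a topological form by Ogus \cite{Ogu73}, is to find the last one that is non-zero. Equivalently, one asks for the \emph{local cohomological defect} \cite{PS24}
\[
\lcdef(X)=\max\{a\mid \CH^a_X(\CO_B)\neq0\}-\codim_BX,
\]
which does not depend on $B$.

For quotients by reductive groups, these problems have been treated one family at a time. Quotients by finite groups have a single non-zero local cohomology module, and it is simple. For the determinantal rings of classical invariant theory, the number of set-theoretic equations was found by Bruns--Schw\"anzl \cite{BS90} and Barile \cite{Bar95}. The composition factors were computed by Raicu--Weyman--Witt \cite{RWW14} and Raicu--Weyman \cite{RW14,RW16}, and their weights in the generic case by Perlman \cite{Per24}. These computations use a second group that acts on the ambient space with finitely many orbits. Toric varieties, which are the quotients by tori, were studied by Kim--Venkatesh \cite{KV25}. To our knowledge, there was no answer for a general reductive group, and even the defect was unknown for the invariants of tuples of matrices under conjugation.

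In this paper, we solve both problems for every reductive group acting on a smooth variety with a good quotient $X$. By the Riemann--Hilbert correspondence, the task is to describe the perverse cohomology of the constant sheaf $\Q_X$. This sheaf is not pure, so the decomposition theorem does not apply to it. We resolve it by the cohomology of smooth stacks built from fixed loci of subtori. The terms of the resolution are pure by a theorem of Kinjo \cite{Kin24}, and the multiplicity of a stratum in each term is an ideal in a polynomial ring.

Several ingredients have precedents. Resolutions indexed by chains of subgroups are standard in equivariant topology; see Dwyer \cite{Dwy97} and, for chains of subtori, Greenlees \cite{Gre16}. Ideals of the kind used below occur in the presentations of the cohomology of semistable loci by Ellingsrud--Str\o mme \cite{ES89} and Brion \cite{Bri91}. The description of the summands of the cohomology of a symmetric stack by Hall induction is due to Bu--Davison--Ib\'a\~nez N\'u\~nez--Kinjo--P\u adurariu \cite{BDIKP25} and Hennecart--Kinjo \cite{HK25}. Finally, the specialization of the Tutte polynomial that we meet also gives the Betti numbers of linear quotients of spheres by tori, as shown by Hughes--Swartz \cite{HS12}.

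\subsection{Main results}

Let $V$ be a representation of a reductive group $H$. Let $T\subset H$ be a maximal torus, $W=\mathrm{N}_H(T)/T$, and $\Lambda=\mathrm{X}^*(T)\otimes\Q$. For a subspace $U\subset\Lambda$, the roots of $H^\circ$ lying in $U$ form a root system. We write $W_U$ for its Weyl group and $\Delta_U$ for the product of its positive roots. For a cocharacter $\lambda$ of $T$, let $e_{U,\lambda}\in\Sym U$ be the product, with multiplicities, of the weights $\beta$ of $V$ such that $\beta\in U$ and $\langle\beta,\lambda\rangle\leq0$. Let $I_U\subset\Sym U$ be the ideal generated by the Hall inductions
\begin{equation}\label{eq-hall}
\sum_{w\in W_U}w\left(\frac{f\,e_{U,\lambda}}{\Delta_U}\right),\qquad f\in\Sym U,\quad\lambda\in\mathrm{X}_*(T).
\end{equation}
We will see that $I_{U'}\subset I_U\Sym U'$ whenever $U\subset U'$.

\begin{definition}\label{def-complex}
A \emph{flat} is a subspace of $\Lambda$ spanned by a possibly empty set of weights of $V$. We set
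\[
C^k(H,V)=\bigoplus_{U_0\subsetneq\dots\subsetneq U_k\text{ flats}}I_{U_0}\Sym U_k,\qquad
(d\phi)(U_0,\dots,U_{k+1})=\sum_{a=0}^{k+1}(-1)^a\phi(U_0,\dots,\widehat{U_a},\dots,U_{k+1}),
\]
where the last sum is taken in $\Sym\Lambda$. This is a complex of $W$-modules, graded by polynomial degree. We denote by $E^{k,j}(H,V)$ the part of degree $j$ in $\rmH^k(C^\bullet(H,V))^W$.
\end{definition}

Now let $G$ be a reductive group acting on a smooth irreducible variety $Y$, with a good quotient $\pi\colon Y\to X$. The main example is a representation $Y$, with $X=\operatorname{Spec}\C[Y]^G$. The variety $X$ is a finite union of smooth connected Luna strata. Each stratum $Z$ has a transverse slice $(H,V)$, and carries a principal bundle under a subgroup $\Gamma\subset\mathrm{N}_G(H)/H$ (see \S\ref{ssec-luna}). The finite group $\pi_0(\Gamma)$ acts on $E^{k,j}(H,V)$, and we let $\CE_Z^{k,j}$ be the associated local system on $Z$.

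\begin{theorem}\label{thm-main}
For all integers $i$ and $k$, there is an isomorphism of pure Hodge modules
\[
\gr^{\mathrm{wt}}_i\,\pH^{i+k}(\Q_X)\cong\bigoplus_{\substack{Z,\,j\\ \dim Z+2j=i}}\IC_{\overline Z}(\CE_Z^{k,j})(-j).
\]
\end{theorem}

\begin{corollary}\label{cor-lc}
Let $X\subset B$ be a closed embedding into a smooth irreducible variety. Then $\CH^a_X(\CO_B)$ has a finite filtration by $\mathcal{D}$-submodules whose associated graded module corresponds to the semisimple perverse sheaf
\[
\bigoplus_{\substack{Z,\,j,\,k\\ \codim_BZ-2j-k=a}}\IC_{\overline Z}(\CE_Z^{k,j})\otimes\C.
\]
In particular,
\begin{equation}\label{eq-lcdef}
\lcdef(X)=\max\{\codim_XZ-2j-k\mid\CE_Z^{k,j}\neq0\}.
\end{equation}
\end{corollary}

\begin{remark}\label{rmk-zero}
If $V^T\neq0$, then every $e_{U,\lambda}$ is zero, and the stratum does not contribute. In general only the degrees $j\leq\frac12\codim_XZ$ can contribute, because $\pH^i(\Q_X)=0$ for $i>\dim X$. So each coefficient is found by a finite computation with the weights and roots of the slice. We do not determine the extensions between the composition factors.
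\end{remark}

For self-dual representations the computation can be done once and for all. Assume that $V\cong V^*$ as $T$-modules and that $V^T=0$. For a line $\ell\subset\Lambda$, let $2n_\ell$ be the number of weights of $V$ on $\ell$, counted with multiplicity. Let $M$ be the multiset that contains a generator of each line $\ell$ with multiplicity
\begin{equation}\label{eq-round}
m_\ell=\begin{cases}2\lfloor n_\ell/2\rfloor&\text{if $\ell$ contains a root of $H^\circ$,}\\ n_\ell&\text{otherwise.}\end{cases}
\end{equation}
Let $\rk M$ be the dimension of its span and $\mathrm{T}_M(x,y)$ the Tutte polynomial of its matroid. For a flat $U$, let $e_U$ be the product of the elements of $M$ lying in $U$. If $w\in W$ preserves $U$, then $we_U=\varepsilon_U(w)e_U$ for a sign $\varepsilon_U(w)$. Let $\mu_w$ be the M\"obius function of the poset of $w$-stable flats.

\begin{theorem}\label{thm-selfdual}
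Under these assumptions, $C^\bullet(H,V)$ has cohomology only in degree $r=\rk M$, and the Hilbert series of this cohomology is $\mathrm{T}_M(0,q)$. Moreover,
\[
\sum_j\dim E^{r,j}(H,V)\,q^j=\frac{(-1)^r}{|W|}\sum_{w\in W}\ \sum_{\substack{U\subset U'\\ w\textnormal{-stable flats}}}\mu_w(U,U')\,\frac{\varepsilon_U(w)\,q^{\deg e_U}}{\det(1-qw\mid U')}.
\]
\end{theorem}

All slices of a self-dual representation are self-dual as $T$-modules, so Theorem \ref{thm-selfdual} and Remark \ref{rmk-zero} cover every stratum of its quotient. The same is true for the moduli spaces in our main application.

\begin{theorem}\label{thm-moduli}
Let $g\geq2$, and let $C$ be a smooth projective curve of genus $g$.
\begin{enumerate}
\item Let $G$ be a connected almost simple group of rank $r$ with root system $\Phi$. Let $X$ be $\Fg^g\git G$, or $G^g\git G$, or the moduli space of topologically trivial semistable $G$-bundles on $C$. Then
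\[
\lcdef(X)=\max\{0,\ (g-1)|\Phi|-2r-2\}.
\]
\item Let $X$ be the moduli space of semistable vector bundles of rank $n$ and degree $d$ on $C$, and let $h=\gcd(n,d)$. Then
\[
\lcdef(X)=\max\{0,\ (g-1)n^2(1-1/h)-2h\}.
\]
\end{enumerate}
\end{theorem}

For $n,g\geq2$, it follows that the ring of invariants of $g$ matrices of size $n$ has defect $\max\{0,\,n((n-1)(g-1)-2)\}$. Le Bruyn and Teranishi \cite{LT90} showed that this ring is a complete intersection exactly when $(n,g)$ is $(2,2)$, $(2,3)$ or $(3,2)$. In every other case the defect is positive, so the variety is not even a set-theoretic complete intersection, in any embedding.

\subsection{Notations and conventions}
\begin{enumerate}
\item We work over $\C$. A reductive group may be disconnected, and $H^\circ$ is the identity component of $H$.
\item Sheaves and cohomology have rational coefficients, and functors between categories of sheaves are derived.
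\item We use mixed Hodge modules \cite{Sai90}, with their $\infty$-categorical enhancement and extension to stacks \cite{Tub24}. We write $\pH^i$ for perverse cohomology, $\CH^i$ for ordinary cohomology sheaves, and $\gr^{\mathrm{wt}}$ for the graded pieces of the weight filtration.
\item If $\CE$ is a local system with finite monodromy on a smooth variety $Z$, then $\IC_{\overline Z}(\CE)$ is perverse and has weight $\dim Z$.
\item Subspaces $U\subset\Lambda$ correspond to subtori $S_U\subset T$ by $U=\mathrm{X}^*(T/S_U)\otimes\Q$. This reverses inclusions, and $\rmH^{2j}(\mathrm{B}(T/S_U))=\Sym^jU$ has Hodge type $(j,j)$.
\end{enumerate}

\section{The resolution by fixed loci}\label{sec-resolution}

In this section, we construct a resolution of $\Q_X$ by pure complexes. We keep $G$ and $\pi\colon Y\to X$ as in Theorem \ref{thm-main}.

\subsection{Luna strata}\label{ssec-luna}

We recall the results that we need from \cite{Lun73}. Let $y\in Y$ have a closed orbit. Its stabilizer $H$ is reductive. Write the normal space to the orbit at $y$ as $V_0\oplus V$, where $H$ acts trivially on $V_0$ and $V^H=0$. We call $(H,V)$ the \emph{transverse slice} at $\pi(y)$. There are a smooth affine $H$-stable locally closed subvariety $A\ni y$ of $Y$ and \'etale maps
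\begin{equation}\label{eq-slice}
X\longleftarrow A\git H\longrightarrow V_0\times V\git H.
\end{equation}
The pullback of $Y$ along the first map is $G\times^HA$. The pullback of $V_0\oplus V$ along the second is $A$, with $y$ lying over the origin.

The \emph{Luna strata} are the connected components of the loci in $X$ on which the conjugacy class of $H$ is constant. They are smooth, locally closed and finite in number. In \eqref{eq-slice}, the stratum $Z$ through $\pi(y)$ corresponds locally to $V_0\times\{0\}$.

The closed orbits over $Z$ form a bundle with fibre $G/H$, and its $H$-fixed points form a principal $\mathrm{N}_G(H)/H$-bundle over $Z$. Let $\widetilde Z$ be the connected component of the latter through $y$, and let $\Gamma\subset\mathrm{N}_G(H)/H$ be its stabilizer. Then $\widetilde Z\to Z$ is a principal $\Gamma$-bundle, and the isomorphism class of the $H$-module $V$ is constant along $\widetilde Z$.

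Every element of $\Gamma$ has a representative that normalizes $T$, unique up to $\mathrm{N}_H(T)$. This representative permutes the weights of $V$ and the roots of $H^\circ$. Hence $\Gamma$ acts on $C^\bullet(H,V)^W$. The identity component acts trivially, since tori have no connected families of automorphisms. This defines the local systems $\CE_Z^{k,j}$.

\subsection{Chains of subtori}

\begin{definition}
A set $\CS$ of subtori of $G$ is \emph{admissible} for $Y$ if it is a finite union of conjugacy classes and contains the maximal tori of the stabilizers of all points with closed orbit.
\end{definition}

Fix such a set. For a chain $\sigma=(S_0\supsetneq\dots\supsetneq S_k)$ in $\CS$, let $G_\sigma$ be the subgroup that normalizes every $S_a$. It is reductive, and it has finite index in $\mathrm{N}_G(S_0)$ because it contains the centralizer of $S_0$.

Every chain is conjugate to a chain in a fixed maximal torus. Two conjugate chains in that torus are conjugate under its normalizer, by the conjugacy of maximal tori in the centralizer of $S_0$. Therefore only finitely many members of $\CS$ lie in a given torus, and there are finitely many conjugacy classes of chains. We define the smooth stack
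\[
\CY_k=\coprod_{\sigma=(S_0\supsetneq\dots\supsetneq S_k)}\big[\,Y^{S_0}/(G_\sigma/S_k)\,\big],
\]
where $\sigma$ runs over representatives of these classes.

Equivalently, $\CY_k$ is presented by the following smooth groupoid. The objects are the pairs $(\sigma,y)$ consisting of any chain $\sigma$ of length $k$ and a point $y\in Y^{S_0}$. The arrows with source $(\sigma,y)$ are the cosets $\gamma S_k\in G/S_k$, and the target of $\gamma S_k$ is $(\gamma\sigma\gamma^{-1},\gamma y)$. Since $Y^{S_0}\subset Y^{S_1}$ and $S_k\subset S_{k-1}$, omitting a member of the chain is a morphism of groupoids. Thus $\CY_\bullet$ is a semisimplicial stack with finitely many non-empty terms, and $\pi$ induces an augmentation $p_k\colon\CY_k\to X$. We set
\[
P^k=p_{k,*}\Q_{\CY_k}.
\]

This construction commutes with \'etale base change on $X$. Moreover, a subtorus of $G$ that fixes a point of $A\subset G\times^HA$ lies in $H$. So the stack $\CY_\bullet$ for $(G,G\times^HA,\CS)$ agrees with the one for $(H,A,\CS_H)$, where $\CS_H$ is the set of members of $\CS$ contained in $H$. Applying this to \eqref{eq-slice}, we obtain the following.

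\begin{lemma}\label{lem-local}
\'Etale locally near $\pi(y)$, the augmented object $\Q_X\to P^\bullet$ is the pullback, along $V_0\times V\git H\to V\git H$, of the corresponding object for $(H,V,\CS_H)$. \qed
\end{lemma}

\subsection{Purity}

We use the following theorem of Kinjo \cite[Theorem 1.1]{Kin24}. If $p$ is the good moduli space morphism of a smooth stack of finite type with affine diagonal, then $p_*\Q$ is pure of weight $0$. In particular, $\pH^i(p_*\Q)$ is semisimple of weight $i$, and $p_*\Q\cong\bigoplus_i\pH^i(p_*\Q)[-i]$.

\begin{proposition}\label{prop-pure}
Each $P^k$ is pure of weight $0$. The $*$- and $!$-restrictions of $P^k$ to each Luna stratum have locally constant cohomology sheaves.
\end{proposition}

\begin{proof}
We may assume that $X$ is affine. On the component indexed by $\sigma$, the map $p_k$ factors as
\[
[\,Y^{S_0}/(G_\sigma/S_k)\,]\longrightarrow Y^{S_0}\git G_\sigma\longrightarrow X.
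\]
Kinjo's theorem applies to the first map. The second map is finite, because $Y^{S}\git\mathrm{N}_G(S)\to Y\git G$ is finite for every reductive subgroup $S$ by \cite{Lun75}. Hence it preserves purity. The last assertion follows from Lemma \ref{lem-local}.
\end{proof}

\subsection{Exactness}

Let $(H,V)$ be the transverse slice at a point $z\in X$. Let $\CL$ be the finite set of subspaces $U\subset\Lambda$ with $S_U\in\CS$. It is $W$-stable, and it contains $0$ because $T\in\CS$. Put
\[
A^k(\CL)=\bigoplus_{U_0\subsetneq\dots\subsetneq U_k\text{ in }\CL}\Sym U_k,
\]
with the differential of Definition \ref{def-complex}.

\begin{proposition}\label{prop-resolution}
The complex $k\mapsto\rmH^*(P^k_z)$, with the alternating sum of the face maps as differential, is $A^\bullet(\CL)^W$. Consequently, the augmentation $\Q_X\to\Tot P^\bullet$ is an isomorphism.
\end{proposition}

\begin{proof}
By Lemma \ref{lem-local}, we may assume that $(G,Y)=(H,V)$ and that $z$ is the origin. Scaling on $V$ contracts $X$ to $z$, and $P^k$ is equivariant for this action. So the stalk of $P^k$ at $z$ is its global cohomology:
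\[
\rmH^*(P^k_z)=\rmH^*(\CY_k)=\bigoplus_\sigma\rmH^*\big(\mathrm{B}(H_\sigma/S_k)\big).
\]
We may choose the representatives $\sigma$ inside $T$, one in each $W$-orbit. The group $H_\sigma/S_k$ has maximal torus $T/S_k$, and its Weyl group is the stabilizer $W_\sigma$ of the chain. If $S_k=S_{U_k}$, the summand indexed by $\sigma$ is therefore $(\Sym U_k)^{W_\sigma}$, and the whole sum is $A^k(\CL)^W$.

This identification is given by restriction to the stacks $\mathrm{B}(T/S_k)$. On these, omitting $S_k$ induces the inclusion $\Sym U_{k-1}\subset\Sym U_k$, and the other face maps induce the identity. This proves the first statement.

By Lemma \ref{lem-cone}, the map $\Q\to A^\bullet(\CL)^W$ is a quasi-isomorphism. Thus the augmentation is an isomorphism on every stalk.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

We now prove Theorem \ref{thm-main}. The remaining ingredient is a geometric description of the ideals $I_U$.

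\begin{proposition}\label{prop-ideal}
Let $V$ be a representation of a reductive group $H$, with null cone $\CN$. Let $U\subset U'$ be subspaces of $\Lambda$, and put $S=S_U$ and $S'=S_{U'}$. Then the image of
\[
\rmH^*_{T/S'}(V^S,V^S\smallsetminus\CN)\longrightarrow\rmH^*_{T/S'}(V^S)=\Sym U'
\]
is $I_U\Sym U'$.
\end{proposition}

We prove this in \S\ref{sec-null}. Restriction from $V^{S'}$ to $V^S$ then gives the inclusion $I_{U'}\subset I_U\Sym U'$ used in Definition \ref{def-complex}.

We begin by choosing $\CS$. For a transverse slice $(H,V)$, let $\CS(H,V)$ be the set of $H$-conjugates of the tori $S_U$, where $U$ is a flat. This set is admissible for $V$. Indeed, a maximal torus of the stabilizer of $v\in V$ may be assumed to lie in $T$, after moving $v$ in its orbit. It is then equal to $S_U$, where $U$ is spanned by the weights occurring in $v$. We let $\CS$ be the set of all $G$-conjugates of the members of the sets $\CS(H,V)$, over all strata. It is admissible for $Y$, since $T=S_0$ is the torus attached to the zero flat.

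By Proposition \ref{prop-resolution}, there is a spectral sequence of mixed Hodge modules with finitely many non-zero columns,
\[
\mathrm{E}_1^{k,i}=\pH^i(P^k)\ \Longrightarrow\ \pH^{i+k}(\Q_X).
\]
By Proposition \ref{prop-pure}, the term $\mathrm{E}_1^{k,i}$ is pure of weight $i$. The differentials after the first one change $i$, so they vanish. Hence
\begin{equation}\label{eq-E2}
\gr^{\mathrm{wt}}_i\,\pH^{i+k}(\Q_X)=\rmH^k\big(\pH^i(P^\bullet)\big).
\end{equation}

The complex $\pH^i(P^\bullet)$ consists of semisimple objects, so it is the direct sum of its parts with a given strict support. By Lemma \ref{lem-support}, these supports are closures of Luna strata. For a stratum $\iota\colon Z\to X$, the part with strict support $\overline Z$ is $\IC_{\overline Z}(J^{i-\dim Z}(P^\bullet))$, where
\[
J^a(P^k)=\im\big(\CH^a(\iota^!P^k)\to\CH^a(\iota^*P^k)\big).
\]
It remains to compute the complex of local systems $J^a(P^\bullet)$. Let $(H,V)$ be the transverse slice of $Z$, and define $\CL$ as in Proposition \ref{prop-resolution}.

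We first compute its fibre. By Lemma \ref{lem-local}, we may do so at the origin of $V\git H$. The summand indexed by a chain $\sigma$ in $T$ is then the image of
\[
\rmH^*_{H_\sigma/S_k}(V^{S_0},V^{S_0}\smallsetminus\CN)\longrightarrow\rmH^*_{H_\sigma/S_k}(V^{S_0}).
\]
Equivariant cohomology for a reductive group is the Weyl-invariant part of equivariant cohomology for a maximal torus. So Proposition \ref{prop-ideal} identifies this image with $(I_{U_0}\Sym U_k)^{W_\sigma}$. Consequently, $J^a(P^\bullet)$ vanishes for odd $a$. The fibre of $J^{2j}(P^\bullet)$ has Hodge type $(j,j)$, and it is the part of degree $j$ in the subcomplex
\[
C^\bullet(\CL)^W\subset A^\bullet(\CL)^W,\qquad C^k(\CL)=\bigoplus_{U_0\subsetneq\dots\subsetneq U_k\text{ in }\CL}I_{U_0}\Sym U_k.
\]

We next compute the monodromy. Let $\CY^0_\bullet$ be the semisimplicial stack attached to $(H,\mathrm{pt},\CS_H)$. The inclusion $\widetilde Z\subset Y^H$ gives a map $\widetilde Z\times\CY^0_\bullet\to\CY_\bullet$ over $X$. Restriction along it maps the pullback of $\CH^*(\iota^*P^\bullet)$ to $\widetilde Z$ into the constant sheaf with fibre $\rmH^*(\CY^0_\bullet)=A^\bullet(\CL)^W$. On each stalk, this is the isomorphism of Proposition \ref{prop-resolution}.

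This trivialization is $\Gamma$-equivariant. Indeed, a representative $\gamma\in\mathrm{N}_G(H)$ of an element of $\Gamma$ is itself an arrow from $(\sigma,y)$ to $(\gamma\sigma\gamma^{-1},\gamma y)$ in $\CY_k$. It follows that $J^*(P^\bullet)$ is the complex of local systems associated with the bundle $\widetilde Z\to Z$ and the complex of $\Gamma$-modules $C^\bullet(\CL)^W$.

Finally, $\CL$ contains all flats but may be larger. Consider the $\Gamma$-equivariant projection
\begin{equation}\label{eq-projection}
C^\bullet(\CL)^W\longrightarrow C^\bullet(H,V)^W.
\end{equation}
The inclusion $\CS(H,V)\subset\CS_H$ of admissible sets for $V$ induces a map between the two resolutions of $\Q_{V\git H}$, compatible with the augmentations. The equality \eqref{eq-E2} holds for both resolutions, so this map is an isomorphism on the second page. On the parts supported at the origin, the map on the first page is \eqref{eq-projection}. Thus \eqref{eq-projection} is a quasi-isomorphism, and $\rmH^k(J^{2j}(P^\bullet))\cong\CE_Z^{k,j}(-j)$. Together with \eqref{eq-E2}, this proves Theorem \ref{thm-main}. \qed

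\begin{proof}[Proof of Corollary \ref{cor-lc}]
Let $\iota\colon X\to B$ be the embedding and $n=\dim B$. Under the Riemann--Hilbert correspondence, $\CH^a_X(\CO_B)$ corresponds to the complexification of $\pH^a(\iota_*\iota^!\Q_B[n])$. This perverse sheaf is the Verdier dual of $\iota_*\pH^{n-a}(\Q_X)$. The local systems $\CE^{k,j}_Z$ come from rational representations of finite groups, so they are semisimple and self-dual. The corollary now follows from Theorem \ref{thm-main}.
\end{proof}

\section{Classes supported on the null cone}\label{sec-null}

We prove Proposition \ref{prop-ideal}. Up to isogeny, $T/S'$ is the product of $T/S$ and a torus that acts trivially on $V^S$. By the K\"unneth formula, we may assume that $U'=U$.

Let $L=\mathrm{Z}_H(S)^\circ/S$. This is a connected reductive group with maximal torus $T/S$ and Weyl group $W_U$, and it acts on $V^S$. The map $V^S\git L\to V\git H$ is finite \cite{Lun75} and commutes with scaling, so only the origin maps to the origin. Hence $\CN_S=\CN\cap V^S$ is the null cone of $V^S$ for $L$.

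Equivariant cohomology for $T/S$ is obtained from equivariant cohomology for $L$ by extending scalars from $(\Sym U)^{W_U}$ to $\Sym U$. It therefore suffices to prove that the elements \eqref{eq-hall} span the image of
\begin{equation}\label{eq-support-map}
\rmH^*_L(V^S,V^S\smallsetminus\CN_S)\longrightarrow\rmH^*_L(V^S)=(\Sym U)^{W_U}.
\end{equation}

For a cocharacter $\lambda$, let $V_\lambda\subset V^S$ be the sum of the weight spaces on which $\lambda$ is positive. It is stable under any Borel subgroup $B_\lambda\supset T/S$ of $L$ for which $\lambda$ is dominant. The map
\[
L\times^{B_\lambda}V_\lambda\longrightarrow V^S
\]
is proper and has image in $\CN_S$. The $L$-equivariant cohomology of its source is $\Sym U$, and the Euler class of $V^S/V_\lambda$ is $e_{U,\lambda}$. By the localization formula on $L/B_\lambda$, its Gysin map sends $f$ to the element \eqref{eq-hall}, up to sign. So these elements lie in the image of \eqref{eq-support-map}.

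By the Hilbert--Mumford criterion, finitely many of these maps cover $\CN_S$. We now use weights, computing each equivariant group on a finite-dimensional approximation of the Borel construction. In degree $a$, the target of \eqref{eq-support-map} is pure of weight $a$. By strictness, the image is therefore the image of the part of weight at most $a$ in the source.

By Poincar\'e duality, this part is the lowest weight part of an equivariant Borel--Moore homology group of $\CN_S$. For a proper surjective map of varieties, the pushforward on $\rmH^{\mathrm{BM}}_b$ is surjective on the part of lowest weight $-b$; see \cite[\S7]{Jan90}. Hence the image of \eqref{eq-support-map} is spanned by the images of the Gysin maps. \qed

\section{Self-dual representations}\label{sec-selfdual}

In this section, we prove Theorem \ref{thm-selfdual}. We assume that $V\cong V^*$ as $T$-modules and that $V^T=0$.

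\subsection{The ideals are principal}

For connected groups, the following lemma corresponds to the summand attached to a generic cocharacter in the decomposition of Hennecart--Kinjo \cite[Theorem 1.5]{HK25}. We need an explicit generator.

\begin{lemma}\label{lem-principal}
For every flat $U$, the ideal $I_U$ is generated by $e_U$.
\end{lemma}

\begin{proof}
Choose a generator $x_\ell$ of each line $\ell$, and put $b_U=\prod_{\ell\subset U}x_\ell^{n_\ell}$. The weights of $V$ come in pairs $\pm\beta$. So $e_{U,\lambda}$ is always divisible by $b_U$, and it is a non-zero scalar multiple of $b_U$ when $\lambda$ is generic.

The group $W_U$ permutes the lines and preserves their multiplicities, so it acts on $b_U/\Delta_U$ through a sign character $\eta$. The elements \eqref{eq-hall} therefore span the space
\[
\frac{b_U}{\Delta_U}\cdot\{f\in\Sym U\mid wf=\eta(w)f\text{ for all }w\in W_U\}.
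\]

If a reflection acts by a sign on a non-zero rational function, that sign is determined by the parity of the order of the function along the reflecting hyperplane. So for a root $\alpha\in U$ on the line $\ell$, we have $\eta(s_\alpha)=(-1)^{n_\ell-1}$.

By \cite{Sta77}, the $\eta$-semi-invariants form a free module of rank one over the invariants. A generator is the product of the positive roots $\alpha\in U$ with $\eta(s_\alpha)=-1$. Hence $I_U$ is principal. In its generator, a line without roots has exponent $n_\ell$. A line containing a root has exponent $n_\ell-1$ if $n_\ell$ is odd, and $n_\ell$ if $n_\ell$ is even. These are the exponents \eqref{eq-round}.
\end{proof}

\subsection{Deletion and contraction}

For the induction, we allow more general posets. Let $\CL$ be a finite set of subspaces of a rational vector space, with $0\in\CL$. Let $M$ be a finite multiset of non-zero vectors such that $U+\Q x\in\CL$ for all $U\in\CL$ and $x\in M$. Let $e_U$ be the product of the elements of $M$ lying in $U$, and define a subcomplex of $A^\bullet(\CL)$ by
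\[
D^k(\CL,M)=\bigoplus_{U_0\subsetneq\dots\subsetneq U_k\text{ in }\CL}e_{U_0}\Sym U_k.
\]

\begin{proposition}\label{prop-tutte}
The cohomology of $D^\bullet(\CL,M)$ is concentrated in degree $\rk M$, and its Hilbert series is $\mathrm{T}_M(0,q)$.
\end{proposition}

\begin{proof}
We use induction on $|M|$. For $M=\varnothing$, this is Lemma \ref{lem-cone}.

Let $x\in M$, and let $M'$ be obtained by deleting one copy of $x$. Let $b$ be the number of elements of $M'$ proportional to $x$, and let $M''$ consist of the images modulo $x$ of the other elements. Put $\CL''=\{U/\Q x\mid x\in U\in\CL\}$. The pairs $(\CL,M')$ and $(\CL'',M'')$ satisfy our hypotheses.

The inclusion $D^\bullet(\CL,M)\subset D^\bullet(\CL,M')$ is an equality on the chains with $x\notin U_0$. On a chain with $x\in U_0$, it has the form
\[
x^{b+1}u\Sym U_k\subset x^bu\Sym U_k,
\]
where $u$ is the product of the elements of $M$ in $U_0$ that are not proportional to $x$. Dividing by $x^b$ and reducing modulo $x$ identifies the quotient with $\bar u\Sym(U_k/\Q x)$. These identifications commute with the differentials. We obtain an exact sequence
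\begin{equation}\label{eq-dc}
0\longrightarrow D^\bullet(\CL,M)\longrightarrow D^\bullet(\CL,M')\longrightarrow D^\bullet(\CL'',M'')\longrightarrow0,
\end{equation}
in which the surjection lowers the polynomial degree by $b$.

Suppose that $M$ is linearly dependent, of rank $r$. Choose $x$ so that $\rk M'=r$. Since $\rk M''=r-1$, the induction hypothesis and \eqref{eq-dc} show that $D^\bullet(\CL,M)$ has cohomology only in degree $r$. Its Hilbert series is $\mathrm{T}_{M'}(0,q)+q^b\,\mathrm{T}_{M''}(0,q)$. The contraction of $M$ by $x$ is $M''$ together with $b$ loops, so this sum is $\mathrm{T}_M(0,q)$.

Suppose that $M$ is non-empty and linearly independent. Then $\mathrm{T}_M(0,q)=0$, and we must show that the complex is acyclic. If $|M|\geq2$, the other two complexes in \eqref{eq-dc} are acyclic by induction. If $|M|=1$, the cohomology of each of them is spanned by the constant $0$-cochain $1$, so the surjection is a quasi-isomorphism.
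\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-selfdual}]
Let $\CL$ be the set of flats. By Lemma \ref{lem-principal}, we have $C^\bullet(H,V)=D^\bullet(\CL,M)$. So Proposition \ref{prop-tutte} gives the first statement.

It follows that the graded trace of $w\in W$ on $\rmH^r(C^\bullet)$ is $(-1)^r$ times the alternating sum of its graded traces on the $C^k$. Only chains of $w$-stable flats contribute to this sum. A chain from $U$ to $U'$ has trace $\varepsilon_U(w)q^{\deg e_U}/\det(1-qw\mid U')$. The sum of $(-1)^k$ over the chains of $w$-stable flats from $U$ to $U'$ is $\mu_w(U,U')$. Averaging over $W$ gives the formula.
\end{proof}

\section{Applications: moduli spaces and classical invariants}\label{sec-applications}

In this section, we evaluate Corollary \ref{cor-lc} in examples. We say that a stratum $Z$ \emph{contributes in degree} $\dim Z+2j+k$ if $\CE_Z^{k,j}\neq0$. By \eqref{eq-lcdef}, the defect is $\dim X$ minus the lowest degree in which a stratum contributes. The open stratum is smooth, so it contributes only in degree $\dim X$.

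\subsection{Moduli spaces}

We use two facts about a non-empty matroid $M$. The constant term of $\mathrm{T}_M(0,q)$ is zero. If $M$ is connected and has at least two elements, the coefficient of $q$ is Crapo's invariant, which is positive \cite{Cra67}.

\begin{proof}[Proof of Theorem \ref{thm-moduli}(1)]
Each of the three spaces is a good quotient of a smooth variety and has dimension $(g-1)\dim G$. The stabilizer $H$ of a point with closed orbit is the centralizer in $G$ of a tuple in $\Fg$, of a tuple in $G$, or of a unitary representation of $\pi_1(C)$. For bundles, see \cite{Ram75,Ram96}.

In all three cases, the normal space to the orbit is the $H$-module
\[
V_0\oplus V\cong\Fh\oplus\Fg^{\oplus(g-1)}.
\]
For tuples, this follows by removing $\Fg/\Fh$ from $\Fg^{\oplus g}$. For a bundle $F$, the normal space is $\rmH^1(C,\operatorname{ad}F)$. The formula then follows from Riemann--Roch, since the $H$-isotypic components of $\operatorname{ad}F$ are flat and so have degree zero. In particular, $V$ is self-dual.

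Let $Z$ be a non-open stratum that contributes. By Remark \ref{rmk-zero}, we have $V^T=0$. Since $V\neq0$, the number $c=\dim T$ is positive. Let $L$ be the centralizer of $T$ in $G$. The tuple or representation takes values in $L$ or in its Lie algebra, so $H$ contains the centre of $L$. By the maximality of $T$, we get $T=\mathrm{Z}(L)^\circ$. Thus $L$ has semisimple rank $r-c$, and $\dim L\geq r+2(r-c)$. Moreover,
\[
\dim Z=\dim(V_0\oplus V)^T=c+(g-1)\dim L.
\]

Since $V^T=0$, the group $H$ acts trivially on $(V_0\oplus V)^T$, and hence on $\operatorname{Lie}T\subset\Fh$. So $H^\circ=T$, and $W$ acts trivially on $\Lambda$. The multiset $M$ consists, up to scalars, of the restrictions to $T$ of the positive roots of $G$ that are not roots of $L$, each taken $g-1$ times. It has rank $c$. By Theorem \ref{thm-selfdual}, the stratum contributes only with $k=c$ and $j\geq1$. The degree of such a contribution is at least
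\[
(g-1)\dim L+2c+2\ \geq\ (g-1)r+2(r-c)+2c+2\ =\ (g+1)r+2.
\]

A general tuple or representation with values in a maximal torus of $G$, or in its Lie algebra, has that torus as its stabilizer. For its stratum, we have $L=T$ and $c=r$, and $M$ consists of all positive roots, each taken $g-1$ times. This matroid is connected because $\Phi$ is irreducible. If it has at least two elements, then $E^{r,1}\neq0$ and the bound is attained. In that case
\[
\lcdef(X)=(g-1)(r+|\Phi|)-(g+1)r-2=(g-1)|\Phi|-2r-2.
\]
Otherwise $r=1$ and $g=2$. Then $\mathrm{T}_M(0,q)=0$, no non-open stratum contributes, and the defect is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-moduli}(2)]
Here $\dim X=(g-1)n^2+1$. Consider a polystable bundle $F=\bigoplus_{a=1}^sF_a^{\oplus m_a}$, where the $F_a$ are distinct stable bundles of rank $n_a$. Its stabilizer is $H=\prod_a\mathrm{GL}_{m_a}$, and its normal space is $\operatorname{Ext}^1(F,F)$. By Riemann--Roch,
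\[
\dim\operatorname{Ext}^1(F_a,F_b)=\delta_{ab}+(g-1)n_an_b.
\]
If some $m_a\geq2$, then $V$ contains $\mathfrak{sl}_{m_a}$. So $V^T\neq0$, and the stratum does not contribute.

Suppose that all $m_a=1$ and that $s\geq2$. Then $H=T$ and $\dim Z=s+(g-1)\sum_an_a^2$. The matroid of $M$ is that of the complete graph on $s$ vertices with $(g-1)n_an_b$ edges between $a$ and $b$. It is connected of rank $s-1$. So the stratum contributes only in degrees at least
\[
(g-1)\sum_an_a^2+2s+1,
\]
and this degree is attained when the graph has at least two edges.

Write $n_a=t_an/h$, where the $t_a$ are positive integers with sum $h$. From $t^2\geq3t-2$ we get $\sum_at_a^2\geq h+2(h-s)$. The displayed degree is therefore smallest for $s=h$, where it equals $(g-1)n^2/h+2h+1$. This stratum is non-empty, since there are infinitely many stable bundles of rank $n/h$ and degree $d/h$. Subtracting from $\dim X$ gives the formula.

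The remaining cases are $h=1$, where there is no non-open stratum, and $g=n=h=2$, where the graph has a single edge. In both cases the defect is zero, as stated.
\end{proof}

\subsection{Binary forms}

If $M$ consists of $m\geq1$ copies of one vector $x$, the complex of Proposition \ref{prop-tutte} is $\Q\oplus x^m\Q[x]\to\Q[x]$. Its cohomology is
\begin{equation}\label{eq-rankone}
R_m=\langle x,x^2,\dots,x^{m-1}\rangle,\quad\text{placed in degree }1.
\end{equation}

\begin{corollary}
Let $X=\Sym^d(\C^2)\git\mathrm{SL}_2$ with $d\geq6$. Then $\lcdef(X)$ equals $d-7$ if $d$ is odd, $d-6$ if $d\equiv2\pmod4$, and $d-8$ if $d\equiv0\pmod4$.
\end{corollary}

\begin{proof}
We have $\dim X=d-2$. By Remark \ref{rmk-zero}, a non-open stratum with finite stabilizer does not contribute.

If $d$ is odd, only the origin remains. There $M$ has $2\lfloor(d+1)/4\rfloor\geq4$ elements, and $W$ acts by $x\mapsto-x$. The lowest invariant in \eqref{eq-rankone} is $x^2$, which contributes in degree $5$.

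If $d$ is even, the slice at the origin has a zero weight. What remains is the one-dimensional stratum of multiples of powers of non-degenerate quadratic forms. The weights of its slice are $\pm4,\pm6,\dots,\pm d$, so $M$ has $d/2-1$ elements. For $d\equiv2\pmod4$ the stabilizer is $T$, and $x$ contributes in degree $4$. For $d\equiv0\pmod4$ the stabilizer is $\mathrm{N}(T)$, and the lowest invariant $x^2$ contributes in degree $6$.
\end{proof}

\subsection{Determinantal varieties}

We finish by comparing our result with \cite{RW14}. Let $p<n\leq m$, and let $X\subset B=\C^{m\times n}$ be the variety of matrices of rank at most $p$. It is the quotient of $\operatorname{Hom}(\C^n,\C^p)\oplus\operatorname{Hom}(\C^p,\C^m)$ by $\mathrm{GL}_p$.

The stratum $Z_s$ of matrices of rank $s$ has stabilizer $\mathrm{GL}_c$, where $c=p-s$. Its group $\Gamma=\mathrm{GL}_s$ is connected, so the local systems on $Z_s$ are trivial. The slice has the weights $x_1,\dots,x_c$ with multiplicity $n-s$, and their negatives with multiplicity $m-s$. The flats are the coordinate subspaces.

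Every $e_{U,\lambda}$ is divisible by the symmetric polynomial $\prod_{x_a\in U}x_a^{n-s}$, with equality when $\lambda$ is negative on all the $x_a$. So this polynomial generates $I_U$, and Proposition \ref{prop-tutte} applies even when $m\neq n$. By the K\"unneth formula, the cohomology of $C^\bullet$ is $R_{n-s}^{\otimes c}$, in degree $c$. Each factor lies in odd degree, so the invariants of the symmetric group are $\bigwedge^cR_{n-s}$. Their Hilbert series is $q^{c(c+1)/2}\binom{n-s-1}{c}_q$.

Let $D_s$ be the simple $\mathcal{D}$-module corresponding to $\IC_{\overline{Z}_s}$. Since $\codim_BZ_s=(m-s)(n-s)$, Corollary \ref{cor-lc} gives
\[
\sum_a[\CH^a_X(\CO_B)]\,t^a=\sum_{s=0}^p[D_s]\;t^{(n-p)^2+(n-s)(m-n)}\binom{n-s-1}{p-s}_{t^2}.
\]
This is the formula of Raicu and Weyman.

\appendix

\section{Two homological lemmas}

We record here two standard facts used in \S\S\ref{sec-resolution}, \ref{sec-proof} and \ref{sec-selfdual}.

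\begin{lemma}\label{lem-cone}
Let $\CL$ be a finite set of subspaces containing $0$. Then the inclusion of the constant $0$-cochains $\Q\to A^\bullet(\CL)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Define $\kappa\colon A^{k+1}(\CL)\to A^k(\CL)$ by
\[
(\kappa\phi)(U_0,\dots,U_k)=\begin{cases}\phi(0,U_0,\dots,U_k)&\text{if }U_0\neq0,\\0&\text{if }U_0=0.\end{cases}
\]
Then $d\kappa+\kappa d$ is the identity in positive degrees. In degree zero, we have $(\kappa d\phi)(U)=\phi(U)-\phi(0)$, and $\phi(0)$ lies in $\Sym0=\Q$.
\end{proof}

\begin{lemma}\label{lem-support}
Let a variety $X$ be partitioned into finitely many smooth connected locally closed strata. Let $P$ be a bounded below pure complex whose $*$- and $!$-restrictions to all strata have locally constant cohomology sheaves. Then the support of every simple summand of $\pH^i(P)$ is the closure of a stratum. For a stratum $\iota\colon Z\to X$ of dimension $d$, the part of $\pH^{a+d}(P)$ with strict support $\overline Z$ is $\IC_{\overline Z}(J^a(P))$, where
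\[
J^a(P)=\im\big(\CH^a(\iota^!P)\to\CH^a(\iota^*P)\big).
\]
This identification is natural in $P$.
\end{lemma}

\begin{proof}
By purity, $P$ is a direct sum of shifts of simple perverse sheaves $F$, and each $F$ inherits the hypothesis of local constancy. The support of $F$ is thus an irreducible closed union of strata, so it is the closure of a stratum.

If the support of $F$ does not contain $Z$, then $\iota^*F=\iota^!F=0$. If it strictly contains $\overline Z$, the support and cosupport conditions give $\CH^b(\iota^*F)=0$ for $b\geq-d$, and $\CH^b(\iota^!F)=0$ for $b\leq-d$. In both cases $J^b(F)=0$ for every $b$. If $F=\IC_{\overline Z}(\CE)$, then $J^{-d}(F)=\CE$, and the other $J^b(F)$ vanish.

It follows that $J^a$ sends both natural maps
\[
P\longleftarrow{}^{\mathrm p}\tau_{\leq a+d}P\longrightarrow\pH^{a+d}(P)[-a-d]
\]
to isomorphisms. On the last term, $J^a$ is the local system of the part with strict support $\overline Z$. This proves the identification and its naturality.
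\end{proof}

\end{document}
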